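\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defprop}[theorem]{Definition/Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\tk}{\mathfrak{t}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\pr}{\mathrm{pr}}

\title{Euclidean distortion in symmetric spaces and buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euclidean distortion growth of a metric space is the worst distortion with which $n$ of its points embed in Hilbert space. For the binary tree it is of order $\sqrt{\log\log n}$, by theorems of Bourgain and Matou\v{s}ek. We prove that it has the same order for every symmetric space of noncompact type and every thick affine building, whatever the rank. The upper bound previously available in higher rank was $\sqrt{\log n}$. We deduce the distortion growth of higher rank lattices, of connected Lie groups and of polycyclic groups.
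\end{abstract}

\tableofcontents

\section{Introduction}

If $S$ is a metric space and $p\in[1,\infty)$, the \textit{distortion} $c_p(S)$ is the infimum of the $D$ for which some map $f:S\to L_p$ satisfies $d(x,y)\le\|f(x)-f(y)\|\le D\,d(x,y)$ for all $x,y\in S$. For most infinite spaces $X$ it is infinite, and one studies instead the sequence
\[c_p^n(X)=\sup\{c_p(S)\mid S\subset X,\ |S|\le n\}.\]
Chang, Naor and Ren \cite{CNR} call $(c_2^n(X))$ the \textit{Euclidean distortion growth} of $X$. It is always $O(\log n)$, by \cite{B85}, but its exact order is known for few spaces. It is $\sqrt{\log n}$ for $\ell_1$, see \cite{CNR}. It is $\sqrt{\log\log n}$ for the infinite binary tree: the lower bound is due to Bourgain \cite{B86}, and the upper bound, valid for all trees, is due to Matou\v{s}ek \cite{Mat}. The bound $O(\log\log n)$ for trees was obtained by Linial, Magen and Saks \cite{LMS}.

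We consider this problem for the higher rank analogues of trees and hyperbolic spaces, namely Euclidean buildings and symmetric spaces of noncompact type. Symmetric spaces of rank one embed quasi-isometrically in finite products of trees \cite{BDS}, so that they and their products are governed by Matou\v{s}ek's theorem. In general, Lang and Schlichenmaier \cite{LS} proved that buildings and symmetric spaces have finite Nagata dimension, and this gives $c_2^n(X)=O(\sqrt{\log n})$, see \cite{NS} and \cite{KLMN}. To our knowledge, no better upper bound was known for irreducible spaces of rank at least two, even for $\mathrm{SL}_3(\R)/\mathrm{SO}(3)$ or for the building of $\mathrm{SL}_3$ over a local field. The lower bound was the one coming from binary trees, which is exponentially smaller. Nagata dimension alone cannot close this gap, since the bound $\sqrt{\log n}$ is attained by nilpotent groups.

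Let $X$ be a symmetric space of noncompact type or a Euclidean building. We prove the following (Theorem~\ref{thmMain} and Corollary~\ref{corGrowth}):
\begin{itemize}
\item any $n$ points of $X$ embed, with distortion bounded independently of $n$, in the $\ell_\infty$-sum of $O(\log\log n)$ Hilbert spaces,
\item $c_p^n(X)=O\big((\log\log n)^{\min(1/2,1/p)}\big)$ for all $p\in[1,\infty)$,
\item this is the exact order if $p>1$ and $X$ is a symmetric space or a thick simplicial building. In particular, for these spaces,
\[c_2^n(X)\asymp\sqrt{\log\log n}.\]
\end{itemize}
In the upper bounds, the building need not be discrete, locally compact or associated with a group, and the constants depend only on its model apartment and its finite Weyl group. Their dependence on the rank is very poor. We do not claim optimality for $p=1$.

Two consequences concern groups with their word metrics.
\begin{itemize}
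\item The same exact orders hold for irreducible lattices of higher rank, such as $\mathrm{SL}_3(\Z)$ (Corollary~\ref{corLattices}).
\item The Euclidean distortion growth of a connected Lie group or of a polycyclic group is of order $1$, $\sqrt{\log\log n}$ or $\sqrt{\log n}$, and an algebraic criterion decides between these (Theorem~\ref{thmLie}). The new ingredient is the upper bound in the second case. The third case rests on a theorem of Ryoo \cite{Ryoo}.
\end{itemize}

\medskip

Here is the idea of the proof. The retraction onto an apartment separates some pairs of points. For the other pairs, it is easy to find a Lipschitz map $f_R$ which separates those at distance about $R$. The difficulty is that the squares of the Lipschitz constants add up over the scales $R$. We construct $f_R$ together with a map $J_R$ which moves the points by at most $R(\log n)^{O(1)}$ and which satisfies, up to a small error,
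\[d\big(J_R(x),J_R(y)\big)^2+c\,\|f_R(x)-f_R(y)\|^2\le d(x,y)^2\]
when $d(x,y)$ is small compared with $R$. Along a sequence of scales whose ratio is a power of $\log n$, these inequalities telescope. One needs $O(\log\log n)$ such sequences to cover all scales.

To obtain $f_R$ and $J_R$, we attach to each point a random gallery of chambers at infinity. Crossing a panel at infinity amounts to choosing an end of a tree (or of a hyperbolic plane), and we choose it with a heavy path decomposition. When a point moves, either its distance to one of the chosen lines varies, and then $J_R$ contracts the motion, or it moves along a parallel set determined by the gallery, and then $f_R$ can be kept constant.

Heavy paths go back to Sleator and Tarjan \cite{ST}, and are the basis of \cite{LMS} and \cite{Mat}. We use the translations $x+_\s u$ toward a chamber at infinity, and the comparison of the retractions centered at two adjacent chambers, in the manner of H\'ebert \cite[Section 4]{Heb}. The numbers that we record along a gallery are a metric version of the Lusztig data of Mirkovi\'c--Vilonen polytopes, see \cite{Kam}.

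\medskip

The plan is the following.

Section~\ref{secSpaces} collects the facts on buildings and symmetric spaces that we need, and Section~\ref{secCoverings} recalls some constructions based on coverings.

In Section~\ref{secGalleries}, we associate a map into Hilbert space with each gallery at infinity.

In Section~\ref{secChoice}, we choose the galleries and construct $f_R$ and $J_R$.

In Section~\ref{secEmbeddings}, we sum over the scales and prove the main theorem.

Section~\ref{secLie} deals with Lie groups.

\section{Buildings and symmetric spaces}\label{secSpaces}

This section sets up a language common to the two kinds of spaces. Its results are standard. We state them with bounded additive errors, which vanish for buildings. General references are \cite{Tits}, \cite{Par}, \cite{KL} and \cite{BH}.

\subsection{Charts and chambers at infinity}

Let $\A$ be a Euclidean vector space and $W\ne\{1\}$ be a finite reflection group of $\A$. Let $\A^+$ be a closed Weyl chamber and $\Pi$ be the set of inward unit normals to its walls. For $\alpha\in\Pi$, we write $s_\alpha$ for the corresponding reflection. Let $w_\circ$ be the longest element of $W$ and $L_0$ be its length. We fix a unit vector $u_0$ in the interior of $\A^+$ and set $c_0=\frac12\min_{\alpha\in\Pi}\langle\alpha,u_0\rangle$.

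Up to Subsection~\ref{subSum} included, $X$ is one of the following CAT(0) spaces. Each comes with a family of isometric embeddings $\iota:\A\to X$, the \textit{charts}, which is stable under precomposition by $W\ltimes\A$. Their images are the \textit{apartments}. The asymptote class of $\iota(\A^+)$ is a \textit{chamber at infinity}, or simply a \textit{chamber}, denoted $\iota(+\infty)$. We say that $\iota(\A)$ \textit{contains} the chambers $(\iota\circ w)(+\infty)$, $w\in W$.
\begin{itemize}
\item $X$ is a Euclidean building modelled on $(\A,W\ltimes\A)$, in the sense of \cite{Tits} and \cite{Par}. Simplicial affine buildings are a special case.
\item $X=\NN_m=\mathrm{GL}_m(\R)/\mathrm{O}(m)$. Here $\A=\R^m$ is the space of diagonal matrices, $W$ is the symmetric group and $\A^+=\{a_1\ge\dots\ge a_m\}$. We view $g\mathrm{O}(m)$ as the Euclidean norm on $\R^m$ for which the columns of $g$ are orthonormal. The charts are the maps $a\mapsto ge^a\mathrm{O}(m)$ and the chambers are the complete flags. Each point is uniquely of the form $\mathsf{n}e^a\mathrm{O}(m)$ with $\mathsf n$ upper unitriangular, and the Riemannian metric is
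\begin{equation}\label{eqMetric}
|da|^2+\frac12\sum_{i<j}e^{-2(a_i-a_j)}(\mathsf n^{-1}d\mathsf n)_{ij}^2 .
\end{equation}
\end{itemize}
Unless otherwise stated, constants, including those implicit in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $(\A,W)$. We write $t_+=\max(t,0)$, and $\ell_2$ stands for a real Hilbert space of arbitrary dimension.

For $\alpha\in\Pi$, two chambers are \textit{$\alpha$-adjacent} if they are of the form $\iota(+\infty)$ and $(\iota\circ s_\alpha)(+\infty)$. They are then distinct. We use the following properties.

\medskip
(X1) For each $x\in X$ and each chamber $\s$, there is a chart $\iota$ with $\iota(0)=x$ and $\iota(+\infty)=\s$. Two charts with the same chamber $\iota(+\infty)$ are at bounded distance on $\A^+$, and they agree on $\A^+$ if they agree at $0$.

(X2) For each chamber $\s$, there is a $1$-Lipschitz map $b_\s:X\to\A$ such that $b_\s\circ\iota$ is a translation whenever $\iota(+\infty)=\s$. For a unit vector $u\in\A^+$, the function $-\langle u,b_\s\rangle$ is a Busemann function of the rays $t\mapsto\iota(tu)$.

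(X3) The chambers form a spherical building with Weyl group $W$, whose apartments are those of $X$. In particular, a gallery whose type is a reduced word is contained in an apartment.

(X4) If $X$ is a building and $\s$ is a chamber, every segment is a finite union of subsegments, each lying in an apartment which contains $\s$.
\medskip

The map $b_\s$ is unique up to an additive constant, which we fix arbitrarily. For a building it is the retraction centered at $\s$. For $\NN_m$ and the standard flag, it is the coordinate $a$ in \eqref{eqMetric}.

\subsection{Translations toward a chamber}

For $x\in X$ and $u\in\A^+$, set $x+_\s u=\iota(u)$, with $\iota$ as in (X1). Then $(x+_\s u)+_\s u'=x+_\s(u+u')$ and $b_\s(x+_\s u)=b_\s(x)+u$. The distance between two asymptotic rays is nonincreasing, so
\begin{equation}\label{eqTransl}
d(x+_\s u,\,y+_\s u')\le d(x,y)+|u-u'|.
\end{equation}

\begin{definition}\label{defAligned}
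A pair $(x,y)\in X^2$ is \emph{aligned with $\s$} if there are $z\in X$ and $u,u'\in\A^+$ such that
\[x=z+_\s u,\qquad d(y,z+_\s u')\le1,\qquad u'-u=b_\s(y)-b_\s(x).\]
\end{definition}

\begin{lemma}\label{lemAlign}
If $d(x,y)\le c_0R$, then $(x+_\s Ru_0,\,y+_\s Ru_0)$ is aligned with $\s$.
\end{lemma}

\begin{proof}
Let $D=d(x,y)$. For $z\in[x,y]$, set $u(z)=Ru_0+b_\s(y)-b_\s(z)$. Then $\langle\alpha,u(z)\rangle\ge D$ for all $\alpha\in\Pi$. The path $z\mapsto z+_\s u(z)$ joins $x+_\s u(x)$ to $y+_\s Ru_0$, so it suffices to show that its length is at most $1$. In a building, it is constant on each subsegment given by (X4), hence constant. In $\NN_m$, we may assume that $\s$ is the standard flag. The path has the same coordinate $\mathsf n$ as $z$, and its coordinate $a$ is constant, equal to that of $z$ plus $u(z)$. By \eqref{eqMetric}, its length is at most $De^{-D}\le1$.
\end{proof}

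\subsection{Adjacent chambers}\label{subAdjacent}

Fix a chamber $\s$ and $\alpha\in\Pi$. The \textit{$\alpha$-panel} of $\s$ consists of $\s$ and of the chambers which are $\alpha$-adjacent to it.

\begin{lemma}\label{lemPanel}
There exist a space $Z$, which is a real tree or a hyperbolic plane of curvature $-2$, a $1$-Lipschitz map $\pi:X\to Z$ and an injection of the $\alpha$-panel of $\s$ in $\partial Z$, such that for each chamber $\tk$ of this panel:
\begin{enumerate}
\item if $\iota(+\infty)=\tk$, then $\pi(\iota(a))=\ell(\langle\alpha,a\rangle)$ for all $a\in\A$, where $\ell$ is a unit speed line from $(\iota\circ s_\alpha)(+\infty)$ to $\tk$,
\item $\langle\alpha,b_\tk\rangle=\beta_\tk\circ\pi$, where $-\beta_\tk$ is a Busemann function of $\tk$ on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a building, $Z$ is the panel tree of \cite[Proposition 4]{Tits}. Its points are the germs at infinity of the sector-panels $x+_\s(\A^+\cap\alpha^\perp)$, the map $\pi$ sends $x$ to this germ, and (1) is the definition of its charts. By (1) and (X4), $\pi$ is $1$-Lipschitz. The two sides of (2) differ by a constant on each apartment containing $\tk$. Any two such apartments meet, so (2) holds for a suitable normalization of $\beta_\tk$.

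For $\NN_m$, the panel consists of the flags $(F_i)$ obtained from one of them by changing a single subspace $F_k$. We take for $Z$ the space of Euclidean norms on $F_{k+1}/F_{k-1}$ up to scaling, and for $\pi(x)$ the norm induced by $x$. If $\tk$ is the standard flag, then $\pi$ is given by the coordinates $\zeta=\mathsf n_{k,k+1}$ and $h=(a_k-a_{k+1})/\sqrt2$, the metric of $Z$ is $dh^2+\frac12e^{-2\sqrt2h}d\zeta^2$, and $\beta_\tk=h$. The assertions follow from \eqref{eqMetric}.
\end{proof}

In the coordinates $(\zeta,h)$ just introduced, the usual formula for the hyperbolic distance gives
\begin{equation}\label{eqHyp}
d\big((\zeta,h),(\zeta',h')\big)=2\max\Big(h,h',\tfrac1{\sqrt2}\log|\zeta-\zeta'|\Big)-h-h'+O(1).
\end{equation}

\begin{defprop}\label{defDelta}
Let $\s'$ be $\alpha$-adjacent to $\s$ and $\ell$ be the line of $Z$ joining them. Let $\delta=\delta_{\s,\s'}$ be the function $c-\langle\alpha,b_\s+b_{\s'}\rangle$ on $X$, where $c$ is the value of $\beta_\s+\beta_{\s'}$ on $\ell$. Then:
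\begin{enumerate}
\item $\delta$ is nonnegative and $2$-Lipschitz, it vanishes on the apartments containing $\s$ and $\s'$, and $\delta(x)=2d(\pi(x),\ell)+O(1)$,
\item the map $s_\alpha b_{\s'}-b_\s-\delta\,\alpha$ is constant on $X$,
\item $\delta(x+_\s u)=\big(\delta(x)-2\langle\alpha,u\rangle\big)_++O(1)$ for all $x\in X$ and $u\in\A^+$.
\end{enumerate}
\end{defprop}

\begin{proof}
In a tree, $c-\beta_\s-\beta_{\s'}=2d(\cdot,\ell)$. In the hyperbolic plane, choose coordinates such that $\beta_\s=h$ and $\ell=\{\zeta=0\}$. Then
\[c-\beta_\s-\beta_{\s'}=\tfrac1{\sqrt2}\log\big(1+\zeta^2e^{-2\sqrt2h}\big)=2\Big(\tfrac1{\sqrt2}\log|\zeta|-h\Big)_++O(1).\]
Together with Lemma~\ref{lemPanel} and \eqref{eqHyp}, this gives (1) and (3).

The component along $\alpha$ of the map in (2) is constant by definition of $\delta$. If $u\in\A^+\cap\alpha^\perp$ is a unit vector, then $-\langle u,b_\s\rangle$ and $-\langle u,b_{\s'}\rangle$ are Busemann functions of the same ray, so their difference is constant. These vectors $u$ span $\alpha^\perp$, whence (2).
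\end{proof}

\subsection{Parallel sets}

\begin{lemma}\label{lemParallel}
For each unit vector $e\in\A^+$, there is a constant $C_e$ with the following property. Let $\iota$ be a chart, $\s=\iota(+\infty)$, and $\Sigma$ be the sum of the Busemann functions of the two ends of the line $\iota(\R e)$, normalized to vanish on this line. Then for all $x,y\in X$ and $t\ge0$,
\[d(x,y)\le d(x+_\s te,\,y+_\s te)+C_e\big(\Sigma(x)+\Sigma(y)+1\big).\]
\end{lemma}

\begin{proof}
The function $\Sigma$ is convex and nonnegative. Let $P$ be the union of the lines parallel to $\iota(\R e)$. If $x,y\in P$, then $d(x+_\s te,y+_\s te)$ does not depend on $t$. By \eqref{eqTransl}, it thus suffices to bound $d(x,P)$ by a constant multiple of $\Sigma(x)+1$. Set $\hat\s=(\iota\circ w_\circ)(+\infty)$ and $\hat e=-w_\circ e\in\A^+$. By (X2),
\begin{equation}\label{eqSigma}
\Sigma=-\langle e,b_\s\rangle-\langle\hat e,b_{\hat\s}\rangle+\text{constant}.
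\end{equation}

Suppose that $X$ is a building. By (X4) applied to $\hat\s$, the convex function $t\mapsto\Sigma(x+_\s te)$ is piecewise affine, and its slopes are among the finitely many numbers $-1-\langle\hat e,we\rangle\le0$, $w\in W$. Hence it is constant from some time $t_0\le C\Sigma(x)$ on, where $C$ depends only on $e$ and $W$. Let $z=x+_\s t_0e$. The $1$-Lipschitz function $\langle\hat e,b_{\hat\s}\rangle$ decreases with unit speed along $z+_\s te$ and increases with unit speed along $z+_{\hat\s}t\hat e$. These two rays therefore form a line, and $z\in P$.

Suppose that $X=\NN_m$. By homogeneity we may take the standard chart. Then $P=\Sigma^{-1}(0)$ is the set of norms for which the eigenspaces of the diagonal matrix $e$ are pairwise orthogonal. The centralizer of $e$ preserves $\Sigma$ and is transitive on $P$. It thus acts cocompactly on $\{x\mid d(x,P)=1\}$, where $\Sigma$ is consequently at least some $c>0$. By convexity, $\Sigma(x)\ge c\,d(x,P)$ as soon as $d(x,P)\ge1$.
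\end{proof}

\section{Maps built from coverings}\label{secCoverings}

We gather here some familiar constructions, with their proofs. Say that a metric space $Y$ has \textit{Nagata constant} $A$ if, for each $r>0$, it has a covering $\mathcal U_r$ by nonempty sets of diameter at most $Ar$ such that each closed ball of radius $r$ meets at most $A$ of them. This property passes to subsets. It holds for some $A$ exactly when $Y$ has finite Nagata dimension.

\begin{lemma}[Lang--Schlichenmaier]\label{lemNagata}
The space $X$ has a Nagata constant depending only on $(\A,W)$.
\end{lemma}

\begin{proof}
Homogeneous Hadamard manifolds and Euclidean buildings have finite Nagata dimension, by \cite[Section 3]{LS}. We repeat the argument for buildings, to check that the constant is uniform. Fix $\s$ and tile $\A$ by half-open cubes $B$ of side $r$, with centers $a_B$. Partition each $b_\s^{-1}(B)$ according to the value of $x+_\s(Cru_0+a_B-b_\s(x))$, where $C$ is a large constant. The pieces have diameter $O(r)$. By the proof of Lemma~\ref{lemAlign}, two points of $b_\s^{-1}(B)$ at distance at most $2r$ lie in the same piece. So a ball of radius $r$ meets at most $3^{\dim\A}$ pieces.
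\end{proof}

In the rest of this section, $Y$ has Nagata constant $A$ and the constants depend on $A$.

\begin{lemma}\label{lemOneScale}
For each $R>0$, there is an $O(1)$-Lipschitz map $G_R:Y\to\ell_2$ such that $R\le\|G_R(x)\|\lesssim R$ for all $x$, and such that $G_R(x)\perp G_R(y)$ when $d(x,y)\ge(A+2)R$.
\end{lemma}

\begin{proof}
Take $G_R(x)=\big((R-d(x,U))_+\big)_{U\in\mathcal U_R}$. Each coordinate is $1$-Lipschitz. At each point, at most $A$ of them are nonzero and one of them equals $R$.
\end{proof}

\begin{lemma}\label{lemShort}
Suppose that the nonzero distances of $Y$ are at least $1$, or that $Y$ is a homogeneous Riemannian manifold. For each $r\ge2$, there is a family of $O(\log r)$ $1$-Lipschitz maps $g:Y\to\ell_2$ such that $\max_g\|g(x)-g(y)\|\gtrsim d(x,y)$ when $d(x,y)\le r$. In the second case, the constants depend on $Y$.
\end{lemma}

\begin{proof}
For a fixed $\epsilon>0$, the distances in $[\epsilon,r]$ are handled by multiples of $O(\log r)$ maps $G_R$, with $R$ a power of $2$. This settles the first case. In the second case, choose $\epsilon$ so that the normal coordinates $\varphi_z$ at each point $z$ are $2$-bi-Lipschitz on $B(z,4\epsilon)$. Let $\chi_z$ be a $\frac1\epsilon$-Lipschitz function with values in $[0,1]$, equal to $1$ on $B(z,2\epsilon)$ and to $0$ outside $B(z,3\epsilon)$. Let $z$ run over a maximal $\epsilon$-separated set. The balls $B(z,3\epsilon)$ have bounded overlap, so $(\chi_z\varphi_z)_z$ is Lipschitz. This map handles the distances at most $\epsilon$.
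\end{proof}

The next lemma combines a partition of unity with the usual device of collapsing very short distances, as in \cite{Bar}.

\begin{lemma}\label{lemSmooth}
Let $S\subset Y$ have at most $n$ points, let $r>0$, and let $g_0:S\to\ell_2$ satisfy $\|g_0(x)-g_0(y)\|\le d(x,y)+r$ for all $x,y$. Then there is an $O(1)$-Lipschitz map $g:S\to\ell_2$ such that $\|g(x)-g_0(x)\|\lesssim r$ for all $x$, and $g(x)=g(y)$ when $d(x,y)\le\frac r{2n}$.
\end{lemma}

\begin{proof}
In the complete graph on $S$, give the edge $xy$ the length $0$ if $d(x,y)\le\frac r{2n}$, and the length $d(x,y)$ otherwise. The resulting path pseudometric $d'$ satisfies $d-\frac r2\le d'\le d$. Let $\mathcal U_r$ be a covering of $S$ as above. For $U\in\mathcal U_r$, choose $x_U\in U$ and set $\chi_U(x)=(\frac r2-d'(x,U))_+$. If $\chi_U(x)\ne0$, then $d(x,U)<r$. Moreover $\sum_U\chi_U\ge\frac r2$. Thus the functions $\hat\chi_U=\chi_U/\sum_{U'}\chi_{U'}$ satisfy $\sum_U|\hat\chi_U(x)-\hat\chi_U(y)|\lesssim d'(x,y)/r$.

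Set $g=\sum_U\hat\chi_U\,g_0(x_U)$. The last two assertions are clear, and they give the Lipschitz bound when $d(x,y)\ge r$. When $d(x,y)<r$, write
\[g(x)-g(y)=\sum_U\big(\hat\chi_U(x)-\hat\chi_U(y)\big)\big(g_0(x_U)-g_0(x)\big),\]
and note that $\|g_0(x_U)-g_0(x)\|\lesssim r$ in each nonzero term.
\end{proof}

We recover the known bound mentioned in the introduction.

\begin{cor}\label{corSqrtLog}
One has $c_2^n(Y)\lesssim\sqrt{\log n}$ for $n\ge2$.
\end{cor}

\begin{proof}
For each $R\in2^\Z$, apply Lemma~\ref{lemSmooth} to a constant multiple of $G_R$, with $r=\epsilon R$ and $\epsilon$ small. The resulting map separates the points at distance at least $(A+2)R$ by $\gtrsim R$. On a pair at distance $D$, its increment is $O(\min(R,D))$, and it vanishes if $R\ge2nD/\epsilon$. Normalize these maps to vanish at a base point and take their direct sum.
\end{proof}

\section{Galleries at infinity}\label{secGalleries}

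Our aim in this section is Proposition~\ref{propGallery}. It provides a substitute for $G_R$ which varies only when the position of the point relative to a given gallery varies. The number of points plays no role yet.

\subsection{Following a gallery}\label{subFollow}

We fix once and for all a word $(\alpha_1,\dots,\alpha_L)$ in $\Pi$ with the following property, where $w_j=s_{\alpha_1}\cdots s_{\alpha_j}$ and $w_0=1$:
\begin{equation}\label{eqWord}
\text{for each }w\in W\text{, there is }i\le L-L_0\text{ such that }w_i=w\text{ and }w_{i+L_0}=ww_\circ .
\end{equation}
Such a word is obtained by concatenation, since it is not required to be reduced. Set $\gamma_j=w_{j-1}\alpha_j$.

We also fix a chamber $\s_0$ and write $b=b_{\s_0}$. From now on, a \textit{gallery of length} $j\le L$ is a sequence $\sigma=(\s_0,\dots,\s_j)$ in which $\s_i$ is $\alpha_i$-adjacent to $\s_{i-1}$ for each $i$. It is \textit{full} if $j=L$.

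Let $\sigma$ be a full gallery and $R\ge1$. Set $\delta_j=\delta_{\s_{j-1},\s_j}$. By Definition/Proposition~\ref{defDelta}~(2),
\begin{equation}\label{eqStep}
w_jb_{\s_j}-w_{j-1}b_{\s_{j-1}}-\delta_j\gamma_j\quad\text{is constant on }X.
\end{equation}
For $x\in X$ and $1\le j\le L$, define
\[x_0=x+_{\s_0}Ru_0,\qquad x_j=x_{j-1}+_{\s_j}Ru_0,\qquad\lambda_j(x)=\delta_j(x_{j-1}).\]
The point $x_j$ depends on $\sigma$ only through $(\s_0,\dots,\s_j)$. One has $d(x,x_j)\lesssim R$ and $d(x_j,y_j)\le d(x,y)$. To a pair $(x,y)$ we attach
\[v_j=w_j\big(b_{\s_j}(y_j)-b_{\s_j}(x_j)\big),\qquad h_j=\langle\gamma_j,v_{j-1}\rangle,\qquad Q_\sigma(x,y)=\sum_{j=1}^L|\lambda_j(y)-\lambda_j(x)|.\]
Thus $h_j=\langle\alpha_j,b_{\s_{j-1}}(y_{j-1})-b_{\s_{j-1}}(x_{j-1})\rangle$. In the definition of $v_j$ one can replace $(x_j,y_j)$ by $(x_{j-1},y_{j-1})$, so \eqref{eqStep} gives
\begin{equation}\label{eqV}
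v_0=b(y)-b(x),\qquad v_j=v_{j-1}+\big(\lambda_j(y)-\lambda_j(x)\big)\gamma_j .
\end{equation}

\begin{lemma}\label{lemActive}
There is a constant $C_1$ such that, if $d(x,y)\le c_0R$, then:
\begin{enumerate}
\item the pair $(x_i,y_i)$ is aligned with $\s_i$ for each $i$,
\item if $\lambda_j(x)\ge C_1R$, then $|\langle\gamma_j,v_i\rangle|\lesssim Q_\sigma(x,y)+1$ for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point is Lemma~\ref{lemAlign}. Apply it for $i=j-1$. By Definition/Proposition~\ref{defDelta}~(1) and (3), there is $a\in\R$ such that
\[\lambda_j(x)=a_++O(1),\qquad\lambda_j(y)=(a-2h_j)_++O(1).\]
As $|h_j|\le R$ and $R\ge1$, the condition $\lambda_j(x)\ge C_1R$ forces $a\ge2|h_j|$ if $C_1$ is large. Then $2|h_j|=|\lambda_j(y)-\lambda_j(x)|+O(1)$. It remains to note that $|v_i-v_{j-1}|\le Q_\sigma(x,y)$, by \eqref{eqV}.
\end{proof}

\subsection{The map attached to a gallery}

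Fix a finite set $S\subset X$. For $I\subset\{1,\dots,L\}$, set $V_I=\bigcap_{j\in I}\gamma_j^\perp$. This is an intersection of walls, so it is spanned by a face of some Weyl chamber. By \eqref{eqWord}, we can choose $i=i(I)$ such that $w_{i+L_0}=w_iw_\circ$ and such that $w_i^{-1}V_I$ is spanned by a face of $\A^+$. Let $e_I$ be a unit vector in the relative interior of this face, or $e_I=0$ if $V_I=\{0\}$. These choices depend only on $(\A,W)$. Let $\pr_I$ be the orthogonal projection on $w_i^{-1}V_I$, and set
\[q_I(z)=z+_{\s_i}\big(Te_I-\pr_I\,b_{\s_i}(z)\big).\]
We take $T$ so large that the vector in parentheses lies in $\A^+$ for all $z$ within distance $1$ of $\{x_i\mid x\in S\}$. On this set, $q_I$ is defined and $2$-Lipschitz, by \eqref{eqTransl}.

\begin{lemma}\label{lemQ}
Let $x,y\in S$, $I\subset\{1,\dots,L\}$ and $i=i(I)$.
\begin{enumerate}
\item If $d(x,y)\le c_0R$ and $\lambda_j(x)\ge C_1R$ for all $j\in I$, then $d\big(q_I(x_i),q_I(y_i)\big)\lesssim Q_\sigma(x,y)+1$.
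\item If $|b(y)-b(x)|\le R$ and $\lambda_j(x),\lambda_j(y)\le(C_1+1)R$ for all $j\notin I$, then $d(x,y)\le d\big(q_I(x_i),q_I(y_i)\big)+O(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (1). The pair $(x_i,y_i)$ is aligned with $\s_i$. Let $z,u,u'$ be as in Definition~\ref{defAligned}, so that $u'-u=w_i^{-1}v_i$. One has
\[q_I(z+_{\s_i}u)=z+_{\s_i}\big(Te_I-\pr_I\,b_{\s_i}(z)+u-\pr_I\,u\big),\]
and likewise for $u'$. Hence $d(q_I(x_i),q_I(y_i))\le d(v_i,V_I)+2$. Now $d(v_i,V_I)\lesssim\sum_{j\in I}|\langle\gamma_j,v_i\rangle|$, and Lemma~\ref{lemActive} applies.

We turn to (2). If $V_I=\{0\}$, then $q_I$ is the identity and the claim is clear. Otherwise, set $e=e_I$. The type of $(\s_i,\dots,\s_{i+L_0})$ is a reduced word for $w_\circ$. By (X3), there is a chart $\iota$ with $\iota(+\infty)=\s_i$ and $(\iota\circ w_\circ)(+\infty)=\s_{i+L_0}$, whose image contains all these chambers. Let $\Sigma$ be as in Lemma~\ref{lemParallel}. By \eqref{eqSigma}, $\Sigma$ is equal to $\langle w_ie,\,w_{i+L_0}b_{\s_{i+L_0}}-w_ib_{\s_i}\rangle$ up to an additive constant. By \eqref{eqStep}, we deduce that
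\[\Sigma=\sum_{j=i+1}^{i+L_0}\langle w_ie,\gamma_j\rangle\,\delta_j ,\]
with no additive constant, since both sides vanish at $\iota(0)$. The terms with $j\in I$ are zero, because $w_ie\in V_I$. For $j\notin I$, one has $\delta_j(x_i)\le\lambda_j(x)+2d(x_i,x_{j-1})\lesssim R$. Thus $\Sigma(x_i)\lesssim R$, and similarly $\Sigma(y_i)\lesssim R$. By Lemma~\ref{lemParallel}, for all $t\ge0$,
\[d(x,y)\le d(x_i,y_i)+O(R)\le d(x_i+_{\s_i}te,\,y_i+_{\s_i}te)+O(R).\]
For $t$ large and $z\in\{x_i,y_i\}$, one has $z+_{\s_i}te=q_I(z)+_{\s_i}\big((t-T)e+\pr_I\,b_{\s_i}(z)\big)$. By \eqref{eqTransl},
\[d(x_i+_{\s_i}te,\,y_i+_{\s_i}te)\le d\big(q_I(x_i),q_I(y_i)\big)+|\pr_I\,w_i^{-1}v_i|.\]
The last term is the norm of the projection of $v_i$ on $V_I$. By \eqref{eqV}, it is at most $|v_0|+\sum_{j\notin I}|\lambda_j(y)-\lambda_j(x)|\lesssim R$.
\end{proof}

\begin{prop}\label{propGallery}
There is a constant $C_2$ with the following property. For each finite $S\subset X$, each $R\ge1$ and each full gallery $\sigma$, there is a map $F_\sigma:S\to\ell_2$ such that for all $x,y\in S$:
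\begin{enumerate}
\item $\|F_\sigma(x)\|\lesssim R$,
\item if $d(x,y)\le c_0R$, then $\|F_\sigma(x)-F_\sigma(y)\|\lesssim Q_\sigma(x,y)+1$,
\item if $d(x,y)\ge C_2R$ and $|b(y)-b(x)|\le R$, then $\|F_\sigma(x)-tF_\sigma(y)\|\ge2^{-L}R$ for all $t\in\R$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\chi_j=\min\big(1,(\lambda_j/R-C_1)_+\big)$ and $\omega_I=\prod_{j\in I}\chi_j\prod_{j\notin I}(1-\chi_j)$, so that $\sum_I\omega_I=1$. If $\omega_I(x)>0$, then $\lambda_j(x)\ge C_1R$ for $j\in I$ and $\lambda_j(x)\le(C_1+1)R$ for $j\notin I$. With $G_R:X\to\ell_2$ as in Lemma~\ref{lemOneScale}, define
\[F_\sigma(x)=\bigoplus_{I\subset\{1,\dots,L\}}\omega_I(x)\,G_R\big(q_I(x_{i(I)})\big).\]
Point (1) is clear. The increment of the component $I$ between $x$ and $y$ is at most a constant times
\[R\,|\omega_I(x)-\omega_I(y)|+\omega_I(x)\,d\big(q_I(x_{i(I)}),q_I(y_{i(I)})\big).\]
The first term is at most $Q_\sigma(x,y)$, so (2) follows from Lemma~\ref{lemQ}~(1).

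For (3), choose $I$ such that $\omega_I(x)\ge2^{-L}$. The component $I$ of $F_\sigma(x)$ has norm at least $2^{-L}R$, and it suffices to check that it is orthogonal to that of $F_\sigma(y)$. This is obvious if $\omega_I(y)=0$. Otherwise it follows from Lemma~\ref{lemQ}~(2) and Lemma~\ref{lemOneScale}, provided that $C_2$ is large enough.
\end{proof}

\section{Choice of the galleries}\label{secChoice}

We now use the bound on the number of points to choose galleries for which $Q_\sigma$ is compensated by a contraction. In this section and in Subsection~\ref{subSum}, $M$ is an integer and $S\subset X$ has at most $2^M$ points. We assume that $M\ge M_0$, where $M_0$ is a sufficiently large constant. The other constants do not depend on $M$ or on $M_0$. If $\nu$ is a finitely supported probability measure, we regard $\sqrt\nu$ as a unit vector of $\ell_2$.

\subsection{Heavy paths in a panel}

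\begin{lemma}\label{lemHeavy}
Let $\s$ be a chamber, $\alpha\in\Pi$ and $K\ge M^2$. There exist a function $\theta:S\to[-3KM,0]$ and, for each $x\in S$, a finitely supported probability measure $\mu_x$ on the chambers which are $\alpha$-adjacent to $\s$, with the following properties. Let $x,y\in S$ and set
\[D=d(x,y),\qquad t=\theta(y)-\theta(x),\qquad h=\langle\alpha,b_\s(y)-b_\s(x)\rangle .\]
\begin{enumerate}
\item One has $|t|\lesssim D+M$ and $\|\sqrt{\mu_x}-\sqrt{\mu_y}\|\lesssim(D+M)/K$.
\item If $(x,y)$ is aligned with $\s$ and $D\le K/2$, then for each $\s'$ in the support of $\mu_x$,
\[th\ge t^2-O\big(M(D+M)\big),\qquad|\delta_{\s,\s'}(y)-\delta_{\s,\s'}(x)|\le2|t|+O(M).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$, $\pi$ and $\beta_\s$ be as in Lemma~\ref{lemPanel}. We call $\beta_\s$ the height. By (X1), each $\pi(x)$, $x\in S$, lies on a line which joins $\s$ to an $\alpha$-adjacent chamber. Choose one for each $x$. We get a set $\mathcal L$ of at most $2^M$ lines, which we identify with the corresponding chambers.

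\textit{Reduction to a tree.} If $Z$ is a tree, let $\mathcal T$ be the union of these lines. Otherwise we use Gromov's tree approximation \cite{Gro}, in the following explicit form. In the coordinates of \eqref{eqHyp}, the lines are vertical, and their abscissas form a finite subset of $\R$. For two distinct abscissas $\zeta,\zeta'$, let $\rho(\zeta,\zeta')$ be the largest gap between consecutive abscissas of the interval that they bound. This is an ultrametric, and $\rho(\zeta,\zeta')\le|\zeta-\zeta'|\le2^M\rho(\zeta,\zeta')$. Let $\mathcal T$ be the tree obtained by gluing the lines $\zeta$ and $\zeta'$ at the heights $\ge\frac1{\sqrt2}\log\rho(\zeta,\zeta')$.

In both cases, the natural map from the union of the lines to $\mathcal T$ preserves heights and changes distances by $O(M)$; in the second case this is \eqref{eqHyp}. Let $z_x\in\mathcal T$ be the image of $\pi(x)$. For $z\in\mathcal T$ and $r\ge0$, write $z+r$ for the point at distance $r$ from $z$ on the upward ray $[z,\s)$. We denote lengths by $|\cdot|$. If $\ell\in\mathcal L$ corresponds to $\s'$, Definition/Proposition~\ref{defDelta}~(1) gives
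\begin{equation}\label{eqDeltaTree}
\delta_{\s,\s'}(x)=2\,\big|[z_x,\s)\setminus\ell\big|+O(M).
\end{equation}

\textit{Construction.} We label each $z\in\mathcal T$ by a line $\ell(z)\in\mathcal L$ containing it, proceeding upward. A point lying on a single line is labelled by this line. The label is kept until the next branch point. A branch point takes the label of one of the branches just below it which carry the largest number of lines. When the label changes along an upward ray, the number of lines through the point at least doubles. So there are at most $M$ changes on each upward ray.

Let $\Omega$ be the set of $z\in\mathcal T$ such that the label is not constant on $[z,z+3K]$, and set
\[\theta(x)=-\big|\Omega\cap[z_x,\s)\big|\in[-3KM,0].\]
Let $\psi(r)=\sqrt2\,\sin(\pi(r-1))$ for $r\in[1,2]$ and $\psi(r)=0$ otherwise. Let $\mu_x$ be the law of $\ell(z_x+Kr)$, where $r$ is random with density $\psi^2$.

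\textit{Proof of (1).} Let $z^*$ be the lowest point of $[z_x,\s)\cap[z_y,\s)$, and set $I_x=[z_x,z^*]$ and $I_y=[z_y,z^*]$. Then $|I_x|+|I_y|\le D+O(M)$, and
\begin{equation}\label{eqTH}
h=|I_x|-|I_y|,\qquad t=|\Omega\cap I_x|-|\Omega\cap I_y| .
\end{equation}
This gives the bound on $t$. The other bound is trivial if $|I_x|+|I_y|>K$. Otherwise, parametrize $[z^*,\s)$ by the height. Then $\mu_x$ and $\mu_y$ are the images, under the label map, of two densities on this ray whose square roots are at distance $\|\psi-\psi(\cdot-h/K)\|_{L_2}\lesssim|h|/K$ in $L_2$. By the Cauchy--Schwarz inequality, this distance does not increase when one takes images.

\textit{Proof of (2).} Since $D\le K/2$ and $K\ge M^2$, we have $|I_x|+|I_y|\le K$. The line $\ell$ corresponding to $\s'$ is the label of a point $z_x+Kr$ with $r\in[1,2]$. This point lies above each $z\in I_x\cup I_y$, at distance at most $3K$. If $z\notin\ell$, then $\ell(z)\ne\ell$, and so $z\in\Omega$. Therefore
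\begin{equation}\label{eqIncl}
I_x\setminus\ell\ \subset\ \Omega\cap I_x\ \subset\ I_x ,
\end{equation}
and likewise for $I_y$.

As $(x,y)$ is aligned with $\s$, Lemma~\ref{lemPanel} gives $d(\pi(x),\pi(y))\le|h|+1$. Hence $|I_x|+|I_y|\le|h|+O(M)$, and one of $I_x$, $I_y$ has length $O(M)$. Suppose that it is $I_y$. By \eqref{eqDeltaTree} and \eqref{eqTH}, the numbers $\frac12\big(\delta_{\s,\s'}(x)-\delta_{\s,\s'}(y)\big)$, $t$ and $h$ are, up to $O(M)$, the lengths of the three sets in \eqref{eqIncl}. Both inequalities follow. If it is $I_x$, the same holds for the opposite numbers, with $I_y$ in place of $I_x$.
\end{proof}

\subsection{A contraction which compensates for one scale}

\begin{prop}\label{propScale}
There are constants $c_3,C_3>0$ with the following property. For each $R\ge1$, there are maps $J:S\to X$ and $f:S\to\ell_2$ such that for all $x,y\in S$, with $D=d(x,y)$:
\begin{enumerate}
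\item $d(x,J(x))\le M^{2L+2}R$ and $\|f(x)\|\lesssim R$,
\item $d(J(x),J(y))\lesssim D+M$,
\item if $D\le c_0R$, then
\[d\big(J(x),J(y)\big)^2+c_3\|f(x)-f(y)\|^2\le D^2+\frac{C_3}M\,(D^2+M^4),\]
\item if $D\ge C_2R$ and $|b(y)-b(x)|\le R$, then $\|f(x)-f(y)\|\ge2^{-L}R$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the notation of Subsection~\ref{subFollow}.

\textit{Construction.} Set $K_j=M^{2(L+1-j)}R$ for $1\le j\le L$. For each gallery $\sigma$ of length $j-1$, apply Lemma~\ref{lemHeavy} to the set $\{x_{j-1}\mid x\in S\}$, the chamber $\s_{j-1}$, the root $\alpha_j$ and $K=K_j$. Denote by $\theta_j^\sigma(x)$ and $\mu_x^\sigma$ the number and the measure attached to $x_{j-1}$. For a longer gallery $\sigma$, the function $\theta_j^\sigma$ is that of its initial part of length $j-1$.

For $x\in S$, define a random full gallery by drawing successively each $\s_j$ according to $\mu_x^{(\s_0,\dots,\s_{j-1})}$. Let $\nu_x^j$ be the law of $(\s_0,\dots,\s_j)$ and $\nu_x=\nu_x^L$. These measures have finite support. Set
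\[f(x)=\bigoplus_\sigma\sqrt{\nu_x(\sigma)}\,F_\sigma(x),\qquad\varphi(x)=\sum_\sigma\nu_x(\sigma)\sum_{j=1}^L100^{-j}\,\theta_j^\sigma(x)\,\gamma_j ,\]
where $\sigma$ runs over the full galleries. One has $|\varphi|\lesssim MK_1=M^{2L+1}R$. Choose $H\lesssim M^{2L+1}R$ such that $Hu_0-\varphi(x)\in\A^+$ for all $x\in S$, and set
\[J(x)=x_0+_{\s_0}\big(Hu_0-\varphi(x)\big).\]
Point (1) holds because $M\ge M_0$. Under the assumptions of (4), Proposition~\ref{propGallery}~(3) shows that the component $\sigma$ of $f(x)-f(y)$ has norm at least $\sqrt{\nu_x(\sigma)}\,2^{-L}R$. This proves (4).

\textit{The random gallery varies slowly.} By the triangle inequality,
\[\Big\|\sqrt{\nu_x^j}-\sqrt{\nu_y^j}\Big\|\le\Big\|\sqrt{\nu_x^{j-1}}-\sqrt{\nu_y^{j-1}}\Big\|+\sup_\sigma\big\|\sqrt{\mu_x^\sigma}-\sqrt{\mu_y^\sigma}\big\|,\]
where $\sigma$ has length $j-1$. Lemma~\ref{lemHeavy}~(1) and the Cauchy--Schwarz inequality then give
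\begin{equation}\label{eqSlow}
\tfrac12\|\nu_x^j-\nu_y^j\|_{\ell_1}\le\Big\|\sqrt{\nu_x^j}-\sqrt{\nu_y^j}\Big\|\lesssim\frac{D+M}{K_j}\qquad(1\le j\le L).
\end{equation}
Let $\E$ be the expectation with respect to $\nu_x$, and set $t_j=\theta_j^\sigma(y)-\theta_j^\sigma(x)$, so that $|t_j|\lesssim D+M$. The number $\theta_j^\sigma(y)$ is at most $3K_jM$ in absolute value and depends only on $(\s_0,\dots,\s_{j-1})$. If we replace $\nu_y$ by $\nu_x$ in the definition of $\varphi(y)$, the term $j=1$ is therefore unchanged, and the term $j\ge2$ changes by $O\big(K_jM(D+M)/K_{j-1}\big)$. As $K_{j-1}=M^2K_j$, we obtain
\begin{equation}\label{eqPhi}
\varphi(y)-\varphi(x)=\E\sum_j100^{-j}t_j\gamma_j+O\Big(\frac{D+M}M\Big).
\end{equation}
With \eqref{eqTransl}, this proves (2).

\textit{The contraction.} Assume that $D\le c_0R$, and fix $\sigma$ in the support of $\nu_x$. By Lemma~\ref{lemActive}~(1), we may apply Lemma~\ref{lemHeavy}~(2) to each pair $(x_{j-1},y_{j-1})$. Writing $\mathcal E=M(D+M)$, we get
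\begin{equation}\label{eqTj}
t_jh_j\ge t_j^2-O(\mathcal E),\qquad|\lambda_j(y)-\lambda_j(x)|\le2|t_j|+O(M).
\end{equation}
By \eqref{eqV}, $|h_j-\langle\gamma_j,v_0\rangle|\le2\sum_{i<j}|t_i|+O(M)$, and thus
\[t_j\langle\gamma_j,v_0\rangle\ge t_j^2-2\sum_{i<j}|t_i||t_j|-O(\mathcal E).\]
Set $\xi_\sigma=v_0-\sum_j100^{-j}t_j\gamma_j$ and $\tau_j=10^{-j}|t_j|$. Expanding the square yields
\begin{align*}
|\xi_\sigma|^2&\le|v_0|^2-2\sum_j\tau_j^2+4\sum_{i<j}10^{i-j}\tau_i\tau_j+\Big(\sum_j10^{-j}\tau_j\Big)^2+O(\mathcal E)\\
&\le D^2-\Big(2-\frac49-\frac1{99}\Big)\sum_j\tau_j^2+O(\mathcal E).
\end{align*}
By \eqref{eqTj}, $Q_\sigma(x,y)^2\lesssim\sum_j\tau_j^2+M^2$. Hence, for some constant $c>0$,
\begin{equation}\label{eqXi}
|\xi_\sigma|^2\le D^2-c\,Q_\sigma(x,y)^2+O(\mathcal E).
\end{equation}

The pair $(x_0,y_0)$ is aligned with $\s_0$. By \eqref{eqTransl} and \eqref{eqPhi}, it follows that
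\[d\big(J(x),J(y)\big)\le|v_0-\varphi(y)+\varphi(x)|+1\le\E|\xi_\sigma|+O\Big(\frac{D+M}M\Big).\]
We square this inequality. Since $|\xi_\sigma|\lesssim D+M$, Jensen's inequality and \eqref{eqXi} give
\[d\big(J(x),J(y)\big)^2\le D^2-c\,\E\,Q_\sigma(x,y)^2+O\Big(\mathcal E+\frac{(D+M)^2}M\Big).\]
On the other hand, by Proposition~\ref{propGallery}~(1) and (2), and by \eqref{eqSlow} for $j=L$,
\[\|f(x)-f(y)\|^2\lesssim\E\|F_\sigma(x)-F_\sigma(y)\|^2+R^2\big\|\sqrt{\nu_x}-\sqrt{\nu_y}\big\|^2\lesssim\E\,Q_\sigma(x,y)^2+1+\frac{(D+M)^2}{M^4}.\]
As $MD\le(D^2+M^4)/M$, all the error terms are $O\big((D^2+M^4)/M\big)$, and (3) follows.
\end{proof}

\section{Construction of the embeddings}\label{secEmbeddings}

We first iterate Proposition~\ref{propScale}, in order to treat $M$ scales with a bounded Lipschitz constant. We then assemble the resulting maps.

\subsection{Summation over the scales}\label{subSum}

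Let $\Gamma=2^\kappa$ be the least power of $2$ such that $\Gamma\ge M^{2L+3}$. Then $\kappa\lesssim\log M$.

\begin{lemma}\label{lemBlock}
Let $R\ge M^3$ and $R_k=\Gamma^kR$. There is an $O(1)$-Lipschitz map $g:S\to\ell_2$ such that for all $x,y\in S$:
\begin{enumerate}
\item $\|g(x)\|\lesssim\Gamma^MR$, and $g(x)=g(y)$ if $d(x,y)\le\Gamma^{-M}R$,
\item if $0\le k<M$, $d(x,y)\ge(C_2+1)R_k$ and $|b(y)-b(x)|\le R_k/2$, then $\|g(x)-g(y)\|\gtrsim R_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $x^0=x$ for $x\in S$. For $k=0,\dots,M-1$, let $J_k$ and $f_k$ be given by Proposition~\ref{propScale} for the set $\{x^k\mid x\in S\}$ and the scale $R_k$, and set $x^{k+1}=J_k(x^k)$. Then
\begin{equation}\label{eqMove}
d(x,x^k)\le M^{2L+2}\sum_{i<k}R_i\le\frac{2R_k}M\le\frac{R_k}4 .
\end{equation}
Let $g_0(x)=\bigoplus_{k<M}f_k(x^k)$. Its norm is $O(\Gamma^MR)$. Under the assumptions of (2), we have $\|g_0(x)-g_0(y)\|\ge2^{-L}R_k$, by \eqref{eqMove} and Proposition~\ref{propScale}~(4). We claim that, for all $x,y\in S$,
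\begin{equation}\label{eqCoarse}
\|g_0(x)-g_0(y)\|\lesssim\Delta,\qquad\text{where }\Delta=d(x,y)+M^2 .
\end{equation}

Set $D_k=d(x^k,y^k)$ and $a_k=\|f_k(x^k)-f_k(y^k)\|$. Let $B\le M_0$ be a constant, to be chosen below, and let $k_0\ge0$ be the least integer such that $R_{k_0}\ge B\Delta$. As $a_k\lesssim R_k$, the indices $k<k_0$ contribute $O(B^2\Delta^2)$ to $\sum a_k^2$. We may thus assume that $k_0<M$.

If $k_0>0$, then \eqref{eqMove} gives $D_{k_0-1}\le d(x,y)+4B\Delta/M\le5\Delta$, so that $D_{k_0}\lesssim\Delta$ by Proposition~\ref{propScale}~(2). This also holds if $k_0=0$. Hence the numbers $E_k=D_k^2+M^4$ satisfy $E_{k_0}\le C\Delta^2$, where $C$ does not depend on $B$. We choose $B$ such that $(c_0B)^2\ge Ce^{C_3}$.

Whenever $D_k\le c_0R_k$, Proposition~\ref{propScale}~(3) reads
\begin{equation}\label{eqTelescope}
E_{k+1}+c_3a_k^2\le\Big(1+\frac{C_3}M\Big)E_k .
\end{equation}
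By induction on $k$, for $k_0\le k<M$,
\[D_k^2\le E_k\le\Big(1+\frac{C_3}M\Big)^{k-k_0}E_{k_0}\le Ce^{C_3}\Delta^2\le(c_0R_k)^2 ,\]
so that \eqref{eqTelescope} holds for all these $k$. Summing, we find
\[c_3\sum_{k_0\le k<M}a_k^2\le E_{k_0}+\frac{C_3}M\sum_{k_0\le k<M}E_k\lesssim\Delta^2 .\]
This proves \eqref{eqCoarse}.

We can now apply Lemma~\ref{lemSmooth} to a constant multiple of $g_0$, with $r=R/M\ge M^2$ and $n=2^M$. After scaling back, we get an $O(1)$-Lipschitz map $g$ at distance $O(R/M)$ from $g_0$. It satisfies (2) because $M\ge M_0$, and (1) because $\Gamma^{-M}R\le r/2^{M+1}$.
\end{proof}

\subsection{Distortion growth}

\begin{theorem}\label{thmMain}
Let $X$ be a finite product of symmetric spaces of noncompact type, Euclidean buildings and Euclidean spaces. There is a constant $C$ with the following property. For each $n\ge3$ and each $S\subset X$ with at most $n$ points, there are $N\le C\log\log n$ maps $F_1,\dots,F_N:S\to\ell_2$ such that
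\[\frac1C\,d(x,y)\le\max_{1\le k\le N}\|F_k(x)-F_k(y)\|\le d(x,y)\qquad\text{for all }x,y\in S.\]
If $X$ is a building, $C$ depends only on $(\A,W)$.
\end{theorem}

\begin{proof}
The statement is trivial for Euclidean spaces. It passes to finite products, to subspaces and to bi-Lipschitz equivalent metrics. By means of the adjoint representation, a symmetric space of noncompact type is bi-Lipschitz equivalent to a totally geodesic submanifold of some $\NN_m$. So we may assume that $X$ is as in Section~\ref{secSpaces}. If $X$ is a building, we rescale it so that the nonzero distances of $S$ are at least $1$. This does not change $(\A,W)$.

Let $M=\max(M_0,\lceil\log_2n\rceil)$. For integers $0\le a<\kappa$ and $l\ge0$, let $g_{a,l}$ be the map of Lemma~\ref{lemBlock} for $R=R_{a,l}=2^a\Gamma^{lM}M^3$. Let $\Phi_a$ be the direct sum over $l$ of the finitely many $g_{a,l}$ which are not constant.

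Let $x,y\in S$ be at distance $D>0$. The indices $l$ such that $\Gamma^{-M}R_{a,l}\ge D$ do not contribute to $\Phi_a(x)-\Phi_a(y)$. Those such that $\Gamma^MR_{a,l}\le D$ contribute $O(D)$ in total, by summing a geometric series. At most two indices remain, and each of them contributes $O(D)$. Thus $\Phi_a$ is $O(1)$-Lipschitz.

Suppose that $D\ge(C_2+1)M^3$. Let $R'$ be the largest number of the form $2^iM^3$, with $i\in\Z_{\ge0}$, such that $(C_2+1)R'\le D$. Then $R'\asymp D$, and $R'=\Gamma^kR_{a,l}$ for some $a$, $l$ and $0\le k<M$. By Lemma~\ref{lemBlock}~(2), either $|b(y)-b(x)|>R'/2$ or $\|\Phi_a(x)-\Phi_a(y)\|\gtrsim R'$.

The pairs with $D<(C_2+1)M^3$ are handled by $O(\log M)$ further maps, given by Lemma~\ref{lemShort} for $Y=S$ or $Y=\NN_m$. Together with $b$ and with suitable multiples of $\Phi_0,\dots,\Phi_{\kappa-1}$, they form the required family, since $\log M\lesssim\log\log n$.
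\end{proof}

From now on, the constants may depend on $p$ and on the spaces under consideration, and $n\ge3$.

\begin{lemma}\label{lemQI}
Let $Y$ be a metric space whose nonzero distances are at least $1$. If $Y$ embeds quasi-isometrically in $Y'$, then $c_p^n(Y)\lesssim c_p^n(Y')$.
\end{lemma}

\begin{proof}
A quasi-isometric embedding $\psi:Y\to Y'$ is Lipschitz. Let $S\subset Y$ be finite and $g:\psi(S)\to L_p$ be noncontracting and $D$-Lipschitz, with $D\ge1$. Then $x\mapsto\big(g(\psi(x)),\mathbf 1_{\{x\}}\big)\in L_p\oplus_p\ell_p(S)$ has distortion $O(D)$.
\end{proof}

Let $\mathbb T$ be the vertex set of the infinite rooted binary tree. By Bourgain's theorem (\cite{B86}, see also \cite{Mat}),
\begin{equation}\label{eqBourgain}
c_p^n(\mathbb T)\gtrsim(\log\log n)^{\min(1/2,1/p)}\qquad\text{for }1<p<\infty .
\end{equation}

\begin{cor}\label{corGrowth}
Let $X$ be as in Theorem~\ref{thmMain} and $p\in[1,\infty)$. Then
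\[c_p^n(X)\lesssim(\log\log n)^{\min(1/2,1/p)}.\]
The reverse inequality holds if $p>1$ and if one of the factors of $X$ is a symmetric space of noncompact type or a thick simplicial affine building, of positive dimension.
\end{cor}

\begin{proof}
For $p\ge2$, the map $(F_1,\dots,F_N)$ has distortion at most $CN^{1/p}$ in the $\ell_p$-sum of $N$ Hilbert spaces. Separable Hilbert spaces embed isometrically in $L_p$ for all $p\ge1$. This gives the upper bound for $p\ge2$, and reduces the case $p<2$ to the case $p=2$.

A factor as in the statement contains an isometric copy of a hyperbolic plane or of a thick simplicial tree. Hence $\mathbb T$ embeds quasi-isometrically in $X$, and we conclude by Lemma~\ref{lemQI} and \eqref{eqBourgain}.
\end{proof}

\begin{remark}
For these spaces, the order of $N$ in Theorem~\ref{thmMain} is also optimal, since $c_2(S)\le C\sqrt N$.
\end{remark}

\begin{cor}\label{corLattices}
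Let $\Lambda$ be a finitely generated nonamenable group which embeds quasi-isometrically in a space as in Theorem~\ref{thmMain}. Then $c_p^n(\Lambda)\asymp(\log\log n)^{\min(1/2,1/p)}$ for $1<p<\infty$. This applies to the irreducible lattices of connected semisimple linear Lie groups of real rank at least $2$ without compact factors, and to the groups acting properly and cocompactly on a thick locally finite affine building of positive dimension.
\end{cor}

\begin{proof}
By \cite{BS}, the tree $\mathbb T$ embeds quasi-isometrically in every finitely generated nonamenable group. The first assertion thus follows from Lemma~\ref{lemQI}, Corollary~\ref{corGrowth} and \eqref{eqBourgain}. In the examples, the orbit maps are quasi-isometric embeddings, by the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR} and by the Milnor--\v{S}varc lemma.
\end{proof}

\section{Case of a Lie group}\label{secLie}

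In this last section, we determine the Euclidean distortion growth of a group $G_0$ which is either a connected Lie group or a polycyclic group. We equip it with the word metric of a compact generating neighborhood of the identity.

A Lie group is \textit{triangulable} if it is isomorphic to a closed connected group of real upper triangular matrices. Every connected Lie group is quasi-isometric to a triangulable one (\cite{Cor} and \cite[Lemma 3.A.1]{CT17}). The same holds for polycyclic groups, which are virtually uniform lattices in connected Lie groups.

Let $G\subset\mathrm{GL}_m(\R)$ be a closed connected group of upper triangular matrices, and let $E$ be the intersection of its lower central series. This is the \textit{exponential radical} of $G$. It consists of unipotent matrices, and $G/E$ is a simply connected nilpotent group. A Cartan subgroup $H$ of $G$ is simply connected and nilpotent, and $G=HE$, see \cite{Cor}. We equip $G$, $H$ and $G/E$ with left-invariant Riemannian metrics, and write $|\cdot|_G$, $|\cdot|_H$ and $|\cdot|_{G/E}$ for the distances to the identity. We use the following results.
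\begin{itemize}
\item One has $|e|_G\lesssim\log(2+\|\log e\|)$ for all $e\in E$ (Guivarc'h \cite{Gui}, Osin \cite{Osin}).
\item If $E\ne\{1\}$, then $G$ has exponential growth, and $\mathbb T$ embeds quasi-isometrically in $G$ (Cornulier and Tessera \cite{CT08}).
\item The groups $G$ and $G/E$ have finite Nagata dimension (Higes and Peng \cite{HP}).
\item If $G/E$ is not abelian, its ball $B_R$ of radius $R\ge2$ satisfies $c_2(B_R)\gtrsim\sqrt{\log R}$ (Ryoo \cite[Theorem 1]{Ryoo}).
\end{itemize}

\begin{theorem}\label{thmLie}
Let $G$ be a triangulable group quasi-isometric to $G_0$, and $E$ be its exponential radical. Then
\[c_2^n(G_0)\asymp\begin{cases}1&\text{if $G$ is abelian,}\\ \sqrt{\log\log n}&\text{if $G/E$ is abelian and $E\ne\{1\}$,}\\ \sqrt{\log n}&\text{if $G/E$ is not abelian.}\end{cases}\]
\end{theorem}

\begin{proof}
The first case follows from Lemma~\ref{lemQI}. For the others, by lifting paths, choose for each $x\in G/E$ a preimage $\tilde x\in H$ such that $|\tilde x|_H\lesssim|x|_{G/E}$.

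Suppose that $G/E$ is abelian and $E\ne\{1\}$. The lower bound comes from $\mathbb T$. For the upper bound, we use Cornulier's result \cite{Cor} that $G$ then embeds quasi-isometrically in a symmetric space of nonpositive curvature, and we recall its proof. Let $o\in\NN_m$ be the standard norm. Write $g\in G$ as $\tilde xe$, where $x$ is its image in $G/E$ and $e\in E$. Then $\|e\|\le\|\tilde x^{-1}\|\,\|g\|$, and $\log e$ is a polynomial in $e$. Hence
\[|g|_G\le|\tilde x|_G+|e|_G\lesssim1+|x|_{G/E}+d(o,go).\]
The equivariant Lipschitz map $g\mapsto(x,go)$ is therefore a quasi-isometric embedding of $G$ in $G/E\times\NN_m$. We conclude by Corollary~\ref{corGrowth} and Lemma~\ref{lemQI}.

Suppose now that $G/E$ is not abelian. The upper bound follows from Corollary~\ref{corSqrtLog} and Lemma~\ref{lemQI}. For the lower bound, we may assume that $n$ is large. Let $R=n^\epsilon$, where $\epsilon>0$ is a small constant. As $G/E$ has polynomial growth, $B_R$ has a $1$-dense subset with at most $n$ points.

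Let $x,y\in B_R$ and $z=x^{-1}y$. The element $e=\tilde z^{-1}\tilde x^{-1}\tilde y$ belongs to $H\cap E$, and $|e|_H\lesssim R$. Since $H$ is nilpotent, $\|\log e\|$ is bounded by a polynomial in $R$, and so $|e|_G\lesssim\log R$. Thus
\[d(x,y)\lesssim d(\tilde x,\tilde y)\lesssim d(x,y)+\log R .\]
Set $D=c_2^n(G_0)$. Compose a nearest point map to the $1$-dense subset, the lift $x\mapsto\tilde x$, a quasi-isometry $G\to G_0$, and an embedding of the resulting points in $\ell_2$ with distortion at most $2D$. After scaling, we get $g_0:B_R\to\ell_2$ such that
\[d(x,y)-O(1)\le\|g_0(x)-g_0(y)\|\lesssim D\big(d(x,y)+\log R\big).\]
Let $S\subset B_R$ be finite. By Lemma~\ref{lemSmooth}, there is an $O(D)$-Lipschitz map $g:S\to\ell_2$ at distance $O(D\log R)$ from $g_0$. It satisfies $\|g(x)-g(y)\|\ge\frac12d(x,y)$ as soon as $d(x,y)\ge CD\log R$, for a suitable constant $C$. Taking its direct sum with the maps of Lemma~\ref{lemShort} for $r=CD\log R$, we obtain $c_2(S)\lesssim D+\sqrt{\log(D\log R)}$.

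An ultraproduct of Hilbert spaces is a Hilbert space, so $c_2(B_R)$ is the supremum of the $c_2(S)$. By Ryoo's theorem,
\[\sqrt{\log R}\lesssim D+\sqrt{\log(D\log R)},\]
and consequently $D\gtrsim\sqrt{\log R}\asymp\sqrt{\log n}$.
\end{proof}

\end{document}
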